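\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\def\br{\mathbb{R}}
\def\bc{\mathbb{C}}
\def\Sol{\mathrm{Sol}_3}
\def\AdS{AdS_3}
\def\dv{\mathop{\rm div}}
\def\dist{\mathop{\rm dist}}
\def\e{\varepsilon}
\def\ph{\varphi}
\def\nl{\nabla}
\def\pd{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\PP{{\cal P}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\noi{\noindent}
\begin{document}

\begin{titlepage}
\vspace*{1cm}
\begin{center}
{\Huge \bf The Bernstein problem in $\mathbf{Sol}_3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{2cm}
\centerline{\bf Abstract}
\vspace{0.5cm}
\noi We classify the entire graphs of constant mean curvature over a totally geodesic plane of the Thurston geometry $\Sol$. All of them are minimal and arise from a triangular factorization of extended solutions of the $SL(2,\br)$ principal chiral model. They are parametrized by one Lipschitz function, one lower semicontinuous function and a sign, subject to explicit conditions.
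\end{titlepage}

\section{Introduction}

Let $\Sol$ be the space $\br^3$ with the metric $e^{2x_3}dx_1^2+e^{-2x_3}dx_2^2+dx_3^2$. In the coordinates $x=x_1$, $y=x_2$, $w=e^{x_3}$ this metric reads
\be w^2dx^2+\frac{dy^2+dw^2}{w^2}.\label{sol}\ee
The level sets of $x$ are totally geodesic hyperbolic planes, orthogonal to the Killing field $\pd_x$. By an {\it entire graph} we mean a surface $x=u(y,w)$, where $u$ is smooth on the whole half-plane $P=\{(y,w):w>0\}$. Graphs over the leaves $x_2={\rm const}$ of the other canonical foliation are congruent to these. The mean curvature $H$ of a graph is given by
\be \dv X_u=\frac{2H}{w},\qquad X_u:=\frac{\nl u}{\sqrt{w^{-4}+|\nl u|^2}},\label{cmc}\ee
where all operators and norms are Euclidean.

The classification of the entire graphs with constant $H$ is called the Bernstein problem. In the introduction to their ICM address \cite{FM10}, Fern\'andez and Mira pose it for all the Thurston geometries. In $\br^3$ only planes occur. In the Heisenberg space, Fern\'andez and Mira \cite{FM09} showed that the entire minimal graphs come in two-parameter families labelled by holomorphic quadratic differentials. For $\Sol$ there are half-space theorems \cite{DMR}, a Jenkins-Serrin theory \cite{Ng}, and explicit entire minimal graphs such as
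\be u=ay+b,\qquad u=\frac aw,\qquad u=\frac{ay}{w},\qquad u=\pm\frac{y}{w^2}\label{ex}\ee
(cf. \cite{DM,Ng}). To our knowledge, no classification has been given.

Can the small isometry group of $\Sol$ be compensated by a hidden symmetry? A similar question was met by Klim\v c\'\i k \cite{K14} for the bi-Yang-Baxter $\sigma$-model. His method is to take an extended solution of the principal chiral model, split off a triangular factor, and recognize in the result a solution of a less symmetric model. A similar factorization for $SL(2,\br)$, with the Gauss decomposition in place of the Iwasawa one, recovers the duality between minimal surfaces of $\Sol$ and maximal surfaces of $\AdS$ used in our proof. A compact symmetry of $\AdS$, which is not an isometry of $\Sol$, turns the Bernstein problem into a Dirichlet problem on a subdomain of a hemisphere.

To state the result, let $J$ be the rotation by $\pi/2$ with $J\pd_y=\pd_w$. If $H=0$, then \eqref{cmc} gives a {\it flux function} $v$, unique up to a constant, such that
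\be J\nl v=X_u.\label{flux}\ee
Since $|\nl v|<1$, it extends to a $1$-Lipschitz function on $\bar P$. Writing $e_\theta=(\cos\theta,\sin\theta)$, we attach to any $1$-Lipschitz function $v$ on $\bar P$ its {\it triple}
\be f(y)=v(y,0),\qquad \ph_\pm(\theta)=\lim_{r\to\infty}\bigl(r\mp v(re_\theta)\bigr)\in\br\cup\{+\infty\},\quad 0<\theta<\pi.\label{data}\ee
The limits exist by monotonicity. We call a triple $(f,\ph_+,\ph_-)$ {\it admissible} if
\begin{itemize}
\item[(i)] $f:\br\to\br$ is $1$-Lipschitz and is not of the form $\pm y+{\rm const}$;
\item[(ii)] $\ph_\pm:(0,\pi)\to\br\cup\{+\infty\}$ are lower semicontinuous, and $\ph_\pm(\theta)>y\cos\theta\mp f(y)$ for all $\theta$ and $y$;
\item[(iii)] at least one of $\ph_+,\ph_-$ is identically $+\infty$.
\end{itemize}
We shall prove that entire graphs of constant mean curvature are minimal and that, up to additive constants, they correspond one-to-one to admissible triples. No growth or curvature condition is assumed. The analogue of the Heisenberg family of \cite{FM09} is the subclass $\ph_\pm\equiv+\infty$, and in $\Sol$ it is far from exhaustive.

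Several ingredients are due to others. Locally, the relation between $u$ and $v$ is an instance of Calabi's duality \cite{Ca}, as extended to Killing submersions by Del Prete, Lee and Manzano \cite{DLM}; in $\sigma$-model terms it is an Abelian T-duality \cite{Bu}. The graph of $v$ is a maximal surface in the anti-de Sitter space $\AdS$. The {\it complete} maximal surfaces of $\AdS$ are described by the work of Bonsante and Schlenker \cite{BS} and of Labourie, Toulisse and Wolf \cite{LTW}, and they account for the subclass $\ph_\pm\equiv+\infty$. Our surfaces are in general incomplete and end on a horizon. The functions $\ph_\pm$ are modelled on the null support functions used in Minkowski space by Bonsante, Seppi and Smillie \cite{BSS}. Lemmas 1 and 2 below are two-dimensional versions of results of Bartnik and Simon \cite{BaS,Ba}; we prove them through the dual minimal graphs, using for Lemma 2 the divergence line argument (cf. \cite{Ma}).

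The article is organized as follows. In Section 2 we check the passage to $\AdS$ directly, prove the classification and examine some special triples, which leads to a sharp characterization of the planes $x=ay+b$. In Section 3 we derive this passage from the extended solution, identify the hidden symmetry, and describe the graphs given by quadratic differentials. Section 4 lists some remaining questions.

\section{Entire minimal graphs in $\Sol$}

We shall need the relation \eqref{flux} on two different surfaces, so we set it up in general. Let $(B,h)$ be an oriented Riemannian surface and let $s>0$ be a smooth function on $B$. Gradients, norms, distances and geodesics on $B$ refer to $h$. On $B\times\br$ consider the metrics
\be s^{-2}h+s^2dx^2,\qquad\qquad s^{-2}(h-dt^2).\label{two}\ee
In the first one, the graph $x=u$ has area $\int\sqrt{s^{-4}+|\nl u|^2}$ and unit normal
\be N=-sX_u+s^{-1}\sqrt{1-|X_u|^2}\,\pd_x,\qquad X_u=\frac{\nl u}{\sqrt{s^{-4}+|\nl u|^2}},\label{normal}\ee
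and it is minimal when $\dv X_u=0$. In the second one, the graph $t=v$ is spacelike with zero mean curvature when
\be |\nl v|<1,\qquad \dv\frac{\nl v}{s^2\sqrt{1-|\nl v|^2}}=0.\label{max}\ee
Smooth solutions of \eqref{max} will be called {\it maximal}. An algebraic manipulation gives
\be J\nl v=X_u\quad\Longleftrightarrow\quad \nl u=\frac{J\nl v}{s^2\sqrt{1-|\nl v|^2}}.\label{dual}\ee
Hence, on a simply connected domain, \eqref{dual} is a bijection between minimal graphs and maximal functions, both taken modulo constants.

\medskip

\noi{\bf Lemma 1}: {\it Let $\bar\Omega\subset B$ be a smoothly embedded closed disc and let $\Psi\in C^\infty(\bar\Omega)$ satisfy $|\nl\Psi|\le\kappa<1$. Then there is a maximal function $v$ on $\Omega$, Lipschitz on $\bar\Omega$, with $v=\Psi$ on $\pd\Omega$.}

\begin{proof}
The field $Y=J\nl\Psi$ is divergence free. On the functions $u\in BV(\Omega)$ of zero mean consider
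\be {\cal F}(u)=\int_\Omega\sqrt{s^{-4}+|Du|^2}-\int_\Omega\la Y,Du\ra\ \ge\ (1-\kappa)\,|Du|(\Omega).\ee
As a function of the vector measure $(dA,Du)$, the integrand is nonnegative, convex and homogeneous of degree one, and it is continuous in the base point. By Reshetnyak's lower semicontinuity theorem \cite[Thm. 2.38]{AFP} and compactness in $BV$, there is a minimizer $u$.

Compactly supported variations do not change the second integral, so $u$ locally minimizes the area. Its subgraph is therefore locally perimeter minimizing in $\Omega\times\br$. This is Miranda's theorem \cite[Ch. 14]{Gi}; its proof by integration along the vertical lines applies because the first metric \eqref{two} does not depend on $x$. In dimension three, the boundary $S$ of such a set is a smooth, properly embedded minimal surface \cite{Si}. The area of $S$ is finite, since $u\in BV(\Omega)$.

The Jacobi function $\la N,\pd_x\ra$ is nonnegative on $S$, so on each component it is positive or identically zero. In the second case the component would be a union of whole vertical lines and would have infinite area. Thus $S$ is transverse to $\pd_x$. By the monotonicity formula, each point of $S$ above a given compact subset of $\Omega$ is the centre of a ball of fixed radius containing a fixed amount of area. So $S$ is bounded above compact sets. Every vertical line therefore meets $S$, and it does so exactly once, since it leaves the subgraph at each crossing. Hence $u$ is smooth in $\Omega$.

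Define $v$ by \eqref{dual}. It is maximal, and it is Lipschitz on $\bar\Omega$. Varying $u$ by an arbitrary $\eta\in C^\infty(\bar\Omega)$, we find
\be 0=\int_\Omega\la X_u-Y,\nl\eta\ra=\int_\Omega d(v-\Psi)\wedge d\eta=\int_{\pd\Omega}(v-\Psi)\,d\eta.\ee
So $v-\Psi$ is constant on $\pd\Omega$, and we subtract this constant.
\end{proof}

\medskip

\noi{\bf Lemma 2}: {\it Let $O_n\subset B$ be increasing open sets with union $O$, and let $v_n$ be maximal functions on $O_n$ converging locally uniformly to $v$. Call $q\in O$ singular if, along a subsequence, there are $q_n\to q$ with $|\nl v_n(q_n)|\to1$. Near a nonsingular point, $v$ is maximal. Through a singular point passes a unit speed geodesic, inextendible in $O$, along which $v$ has slope $1$.}

\begin{proof}
Near a nonsingular point we have $|\nl v_n|\le\kappa<1$ for large $n$. There \eqref{max} is uniformly elliptic, and the interior estimates \cite{GT} give smooth convergence.

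Let $q$ be singular. On a small disc about $q$, let $u_n$ be dual to $v_n$, with $u_n(q_n)=0$. The graph $S_n$ of $u_n$ carries a positive Jacobi function and is thus stable. Schoen's estimate \cite{Sch} bounds the second fundamental form of a stable two-sided minimal surface in terms of the ambient geometry and the distance to its boundary. Along a subsequence, the intrinsic discs of a fixed radius about $(q_n,0)$ therefore converge smoothly to a minimal disc $S$ through $(q,0)$. On $S$ the Jacobi function $\la N,\pd_x\ra$ is nonnegative, and by \eqref{normal} it vanishes at $(q,0)$. So it vanishes identically, and $S$ is a piece of a cylinder $\gamma\times\br$. The area of $\gamma\times[0,1]$ is the $h$-length of $\gamma$, so $\gamma$ is a geodesic.

A short arc of $\gamma\times\{0\}$ centred at $(q,0)$ is a $C^1$ limit of arcs in $S_n$. Along their projections, $X_{u_n}$ tends to a unit normal of $\gamma$, again by \eqref{normal}. Hence $\nl v_n$ tends to a unit tangent of $\gamma$. After orienting $\gamma$ and integrating, we see that $v$ has slope $1$ on an arc with $q$ in its interior.

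Prolong this arc as long as the slope remains $1$, and suppose that it ends at a point $q'\in O$. Then $v$ is not maximal near $q'$. So $q'$ is singular and is interior to a second arc of slope $1$. The two oriented arcs have the same tangent at $q'$: otherwise they would contain a broken path of slope $1$, and cutting its corner would contradict the fact that $v$ is locally $1$-Lipschitz. The first arc thus continues past $q'$, which is absurd.
\end{proof}

\medskip

Our first choice of $(B,h,s)$ is the Euclidean half-plane $P$ with $s=w$. The metrics \eqref{two} are then those of $\Sol$ and of the Poincar\'e patch of $\AdS$. Our second choice is the open hemisphere
\be D=\{0<\chi<\pi,\ 0<\theta<\pi\},\quad h=d\chi^2+\sin^2\!\chi\,d\theta^2,\quad s=\sin\chi\sin\theta.\ee
The time coordinate on $D\times\br$ will be called $\tau$. Let $o,o'\in\pd D$ be the poles $\chi=0$ and $\chi=\pi$, and let $\delta=\pi-\chi$ be the distance to $o'$. For $(y,w)=re_\theta$, the Penrose transformation
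\be \tau=\arctan(r+t)-\arctan(r-t),\qquad \chi=\arctan(r+t)+\arctan(r-t)\label{pen}\ee
identifies $\bar P\times\br$ conformally with $\PP=\{(q,\tau)\in\bar D\times\br:|\tau|<\delta(q)\}$. Its inverse is $(r,t)=(\sin\chi,\sin\tau)/(\cos\tau+\cos\chi)$, and for $w>0$ it gives
\be \frac{dy^2+dw^2-dt^2}{w^2}=\frac{h-d\tau^2}{s^2}.\label{iso}\ee
The translations in $\tau$ are isometries of the right hand side, although they do not preserve $\PP$. They are the hidden symmetry mentioned in the Introduction.

\medskip

\noi{\bf Lemma 3}: {\it The rule ${\rm graph}\,v=\PP\cap{\rm graph}\,T$ defines a bijection between the $1$-Lipschitz functions $v$ on $\bar P$ and the $1$-Lipschitz functions $T$ on $\bar D$ with $T(o')=0$ and $|T(o)|<\pi$. The set
\be U=\{q\in D:|T(q)|<\delta(q)\}\ee
is a simply connected domain, and the graph of $v$ over $P$ is the graph of $T$ over $U$. The triple of $v$ and the pair $(U,T|_{\bar D\setminus U})$ determine each other.}

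\begin{proof}
We use repeatedly that $t-v$ and $\tau-T$ increase strictly along future directed timelike curves, for any $1$-Lipschitz $v$ and $T$.

Let $T$ be given. By \eqref{pen}, each line $\{p\}\times\br$ is a timelike curve from $(o,-\pi)$ to $(o,\pi)$. It meets the graph of $T$ exactly once, and this defines $v(p)$. No two points of the graph of $v$ are joined by a timelike segment, so $v$ is $1$-Lipschitz.

Let $v$ be given. For $q\neq o'$, the function $t-v$ increases strictly on $\{q\}\times(-\delta(q),\delta(q))$. Let $T(q)$ be its zero if there is one. Put $T(q)=\delta(q)$ if it is always negative, $T(q)=-\delta(q)$ if it is always positive, and $T(o')=0$. Then $T(o)=2\arctan v(0)$. Suppose that $T(q_1)>T(q_2)+\dist(q_1,q_2)$. There is then a future directed timelike curve in $\bar D\times\br$ from a point $(q_2,\tau_2)$ to a point $(q_1,\tau_1)$ with
$$\tau_2>T(q_2)\ge-\delta(q_2),\qquad \tau_1<T(q_1)\le\delta(q_1).$$
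Since $\tau\pm\delta$ increase along it, the curve lies in $\PP$. But $t-v$ is positive at its start and negative at its end, which is impossible. So $T$ is $1$-Lipschitz.

In both constructions $|T|\le\delta$, and $t-v$ has the same sign as $\tau-T$ on $\PP$. They are therefore inverse to each other. They also show that $f$ and $T|_{\pd D}$ determine each other, and that the graph of $v$ over $P$ is that of $T$ over $U$.

Now fix $\theta\in(0,\pi)$ and insert $t=v(re_\theta)$ into \eqref{pen}. As $r$ grows from $0$ to $\infty$, the coordinate $\chi$ increases strictly from $0$ to
\be \rho(\theta)=\arctan\ph_+(\theta)+\arctan\ph_-(\theta).\ee
Hence $U=\{0<\chi<\rho(\theta)\}$. Since $U$ is open, any compact subset of it can be moved into a coordinate rectangle inside $U$ by shrinking $\chi$. So $U$ is connected and simply connected. At least one of $\ph_\pm(\theta)$ is infinite, because $(r-v)+(r+v)=2r$. If $\ph_\pm(\theta)$ is finite, then $\tau\to\pm(\pi-\rho(\theta))$ along the ray, and by continuity $T=\pm\delta$ on the rest of the meridian. If both are infinite, then $\rho(\theta)=\pi$. Thus $(\ph_+,\ph_-)$ and $(U,T|_{D\setminus U})$ determine each other.
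\end{proof}

\medskip

A smooth spacelike surface is transverse to both $\pd_t$ and $\pd_\tau$. By \eqref{iso}, it follows that $v$ is maximal on $P$ if and only if $T$ is maximal on $U$.

\medskip

\noi{\bf Theorem (Entire graphs)}: {\it Every entire graph of constant mean curvature in $\Sol$ is minimal. The formulas \eqref{flux} and \eqref{data} define a bijection from the set of entire minimal graphs, modulo $u\to u+c$, onto the set of admissible triples, modulo $(f,\ph_\pm)\to(f+c,\ph_\pm\mp c)$.}

\begin{proof}
Integrating \eqref{cmc} over $[0,L]\times[1,a]$ and using $|X_u|<1$, we get $|H|L\log a\le L+a-1$. Letting first $L$ and then $a$ tend to infinity gives $H=0$. By \eqref{dual}, it remains to show that \eqref{data} is a bijection from the maximal functions on $P$ onto the admissible triples.

We record two properties of a $1$-Lipschitz function $v$ on $\bar P$. For $p,p_0\in\bar P$ and a unit vector $e$ we have $|p_0+re-p|=r+\la p_0-p,e\ra+o(1)$ as $r\to\infty$. Taking $e=e_\theta$, we deduce that for every $p_0$
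\be \lim_{r\to\infty}\bigl(\la p_0+re_\theta,e_\theta\ra\mp v(p_0+re_\theta)\bigr)=\sup_{p\in\bar P}\bigl(\la p,e_\theta\ra\mp v(p)\bigr)=\ph_\pm(\theta).\label{sup}\ee
Taking $e=(1,0)$ and $e=(-1,0)$, we deduce that
\be v=\pm y+c\ \hbox{ on one line }w={\rm const}\quad\Longrightarrow\quad v=\pm y+c\ \hbox{ on }\bar P.\label{line}\ee

\smallskip
\noi{\it Admissibility.} Let $v$ be maximal on $P$. Condition (i) follows from \eqref{line} and $|\nl v|<1$. By \eqref{sup}, the $\ph_\pm$ are suprema of continuous functions, hence lower semicontinuous. The inequality in (ii) holds because $\la p,e_\theta\ra\mp v(p)$ increases strictly along the ray from $(y,0)$ in the direction $e_\theta$. If $\ph_+(\theta_1)$ and $\ph_-(\theta_2)$ were both finite, then $\la p,e_{\theta_1}+e_{\theta_2}\ra$ would be bounded above on $P$. This fails for $p=(0,w)$, so (iii) holds.

\smallskip
\noi{\it Uniqueness.} Let two maximal functions have the same triple. By Lemma 3 they give functions $T_1,T_2$ which are continuous on $\bar D$, maximal on the same domain $U$, and equal outside $U$. Equation \eqref{max} involves only derivatives of the unknown. On $U$, the difference $T_1-T_2$ therefore solves a linear, locally uniformly elliptic equation without zeroth order term. Suppose that its maximum over $\bar D$ is positive. The set where the maximum is attained is compact and contained in $U$, and it is open by the strong maximum principle. This is impossible. By symmetry, $T_1=T_2$.

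\smallskip
\noi{\it Existence.} Let $(f,\ph_+,\ph_-)$ be admissible. The change $v\to-v$ exchanges $\ph_+$ and $\ph_-$ and reverses the sign of $f$, so we may assume $\ph_-\equiv+\infty$. For $p=(y,w)$ put
\be \psi(p)=\max\Bigl\{f(y),\ \sup_{\theta}\bigl(\la p,e_\theta\ra-\ph_+(\theta)\bigr)\Bigr\}.\ee
By (ii), $\ph_+>-f(0)$. So $\psi$ is finite and $1$-Lipschitz, and (ii) also gives $\psi(y,0)=f(y)$. For $0<\theta<\pi$ we have $r-|f(r\cos\theta)|\to+\infty$. Moreover, since $\ph_+$ is lower semicontinuous and bounded below,
$$\lim_{r\to\infty}\ \sup_{\theta'}\bigl(r\cos(\theta-\theta')-r-\ph_+(\theta')\bigr)=-\ph_+(\theta).$$
These two limits show that $\psi$ has the prescribed triple. Let $\Psi$ and $U$ correspond to $\psi$ by Lemma 3.

Exhaust $U$ by increasing smooth discs $U_n$ with $\bar U_n\subset U$. Multiplying $\Psi$ by a constant slightly smaller than $1$ and mollifying, we obtain $\Psi_n\in C^\infty(\bar U_n)$ with $|\nl\Psi_n|<1$ and $|\Psi_n-\Psi|\le1/n$ on $\bar U_n$. Lemma 1 gives a maximal function $T_n$ on $U_n$ with boundary values $\Psi_n$. Extend it by $\Psi$ to $\bar D\setminus\bar U_n$. Then
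\be |T_n(q)-T_n(q')|\le\dist(q,q')+2/n,\qquad q,q'\in\bar D.\ee
Indeed, join $q$ to $q'$ by a minimizing arc in $\bar D$. If the arc stays in $U_n$, use $|\nl T_n|<1$. Otherwise compare with $\Psi$ at its first and last points outside $U_n$. By the Arzel\`a-Ascoli argument, a subsequence of $T_n$ converges uniformly to a $1$-Lipschitz function $T$, which equals $\Psi$ outside $U$.

We claim that no point of $U$ is singular. Otherwise, by Lemma 2, $T$ has slope $1$ on a great circle arc $\gamma$ inextendible in $U$. As $\gamma$ lies in an open hemisphere, it has two endpoints. They belong to $\pd U$, where $T=\Psi$. Being $1$-Lipschitz, $\Psi$ must also have slope $1$ on $\gamma$. The graph of $\psi$ over $P$ thus contains a null geodesic which is inextendible in $P\times\br$. Null geodesics are conformally invariant, so this one is straight in the coordinates $(y,w,t)$. There are two possibilities for its projection to $P$.
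\begin{itemize}
\item It is a whole line $w={\rm const}$. Then \eqref{line} gives $f=\pm y+c$, contrary to (i).
\item It is a ray from some $(y,0)$ in a direction $e_\theta$, along which $\psi=f(y)\pm r$. Then \eqref{sup} gives $\ph_\pm(\theta)=y\cos\theta\mp f(y)$, contrary to (ii).
\end{itemize}
This proves the claim, and $T$ is maximal on $U$.

Finally, $|T|\le\delta$ because $T(o')=0$. Equality at a point $q\in U$ would force the slope $\pm1$ on the arc from $o'$ to $q$, whereas $|\nl T(q)|<1$. Hence Lemma 3 attaches the same domain $U$ to $T$ as to $\Psi$, and the two functions agree outside $U$. The function $v$ which corresponds to $T$ is therefore maximal on $P$ and has the same triple as $\psi$.
\end{proof}

\medskip

We now turn to special triples, beginning with those of the examples \eqref{ex}. One checks from \eqref{dual} the following table, in which $|\kappa|<1$, $a>0$ and $\ph_-\equiv+\infty$:
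$$\begin{array}{c|c|c|c}
u&v&f&\ph_+\\ \hline
-\kappa/(w\sqrt{1-\kappa^2})&\kappa y&\kappa y&+\infty\\
-y/w^2&\sqrt{y^2+w^2/2}&|y|&+\infty\\
-y/(aw)&\sqrt{a^2+y^2+w^2}&\sqrt{a^2+y^2}&0\\
-ay&\int_0^w a\sigma^2(1+a^2\sigma^4)^{-1/2}d\sigma&0&\hbox{finite only at }\pi/2
\end{array}$$
In the last row,
\be \ph_+(\pi/2)=\frac1{\sqrt a}\int_0^\infty\Bigl(1-\frac{\sigma^2}{\sqrt{1+\sigma^4}}\Bigr)d\sigma.\label{planes}\ee
The freedom left in $\ph_\pm$ depends strongly on $f$. For $f=|y|$, {\it every} positive lower semicontinuous $\ph_+$ gives an entire minimal graph. For $f=0$ only one parameter is left, and this yields a theorem of the classical Bernstein type. It needs no hypothesis for large $|y|$ or $w$, and the example $u=a/w$ shows that it is sharp.

\medskip

\noi{\bf Corollary 1}: {\it If an entire minimal graph satisfies $w\,u(y,w)\to0$ as $w\to0$, locally uniformly in $y$, then $u=ay+b$.}

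\begin{proof}
Fix $p_0=(y_0,0)$ and, for $\lambda>0$, set
$$u_\lambda(p)=\lambda u(p_0+\lambda p),\qquad v_\lambda(p)=\lambda^{-1}\bigl(v(p_0+\lambda p)-f(y_0)\bigr).$$
These functions are again related by \eqref{dual}. By hypothesis, $u_\lambda\to0$ locally uniformly on $P$ as $\lambda\to0$. For $0\le\eta\in C_c^\infty(P)$ we have
$$\int\eta\, w^{-2}|\nl v_\lambda|^2\le\int\eta\la X_{u_\lambda},\nl u_\lambda\ra=-\int u_\lambda\la X_{u_\lambda},\nl\eta\ra\to0.$$
The $v_\lambda$ are $1$-Lipschitz and vanish at the origin, so $v_\lambda\to0$ locally uniformly on $\bar P$. Evaluating at $(\pm1,0)$ gives $f'(y_0)=0$. Thus $f$ is constant, say $f=0$.

Condition (ii) now forces $\ph_\pm(\theta)=+\infty$ for $\theta\neq\pi/2$ and $\ph_\pm(\pi/2)>0$. By (iii), at most one of these two values is finite. According to \eqref{planes}, all such triples are realized by $u=ay$ with $a\in\br$. The uniqueness in the Theorem finishes the proof.
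\end{proof}

\medskip

In contrast, a bound on the slope gives no rigidity. By \eqref{normal}, the angle between $N$ and $\pd_x$ has sine $|\nl v|$.

\medskip

\noi{\bf Corollary 2}: {\it The entire minimal graphs on which this angle stays bounded away from $\pi/2$ are exactly those with $\ph_\pm\equiv+\infty$ and $\|f'\|_\infty<1$. Modulo translations in $x$, they are thus parametrized by the open unit ball of $L^\infty(\br)$.}

\begin{proof}
If $\sup|\nl v|<1$, the triple clearly has this form. Conversely, let $\ph_\pm\equiv+\infty$ and $\|f'\|_\infty=\kappa<1$, and suppose that $|\nl v(y_n,w_n)|\to1$. The maximal functions
$$v_n(p)=w_n^{-1}\bigl(v((y_n,0)+w_np)-f(y_n)\bigr)$$
have $\ph_\pm\equiv+\infty$, so the corresponding $T_n$ are maximal on all of $D$. Along a subsequence, $v_n\to v_\infty$ and $T_n\to T$, and the limits correspond to each other. The boundary value of $v_\infty$ is $\kappa$-Lipschitz.

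The point $(0,1)$ is singular for $v_n$. By Lemma 2 on $P$, the limit graph contains a null segment, so $T$ is not maximal on $D$. By Lemma 2 on $D$, it has slope $1$ on a half great circle joining two antipodal points of $\pd D$. Being $1$-Lipschitz, $T$ then has slope $1$ on both arcs of $\pd D$ between these points. The graph of $v_\infty(\cdot,0)$ is therefore piecewise null, which contradicts $\kappa<1$.
\end{proof}

\section{Extended solutions and the hidden symmetry}

The proof of the Theorem rests on the passage to $\AdS$ and on the translations in $\tau$. We now explain how both can be recovered from a construction similar to that of \cite{K14}.

Let $\Sigma$ be a simply connected Riemann surface with Hodge operator $*$. Let $g:\Sigma\to G=SL(2,\br)$ and $j=g^{-1}dg$. The equation $d*j=0$ of the principal chiral model says that $g$ is harmonic for the metric $\frac12{\rm tr}\,j^2$. It is equivalent to the solvability, for all $\e\in\br\cup\{\infty\}$, of the linear system \cite{ZM,U}
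\be l(\e)^{-1}dl(\e)=\frac{j+\e*j}{1+\e^2}.\label{ext}\ee
The solution $l(\e)$ is the extended solution. We choose its value at a base point smoothly in $\e$ and such that $l(0)=g$ and $l(\infty)=1$.

In \cite{K14} the group is compact, and the extended solution is evaluated at a complex spectral parameter and factorized according to $G^\bc=AN\cdot G$. For the split group, the place of $G^\bc$ is taken by $G\times G$, and that of $AN$ by the pairs $(b_+,b_-)$ of upper and lower triangular matrices with reciprocal positive diagonals. Accordingly, we evaluate $l$ at two points and write
\be \bigl(l(0),l(\infty)\bigr)=(b_+k,\,b_-k),\qquad k\in G.\label{fac}\ee
Unlike the Iwasawa decomposition, this one is not global: it exists precisely where $g_{22}>0$. There we can define functions $w>0$, $\alpha=y+t$ and $\beta=y-t$ by
\be b_+=\frac1{\sqrt w}\begin{pmatrix}w&\alpha\\0&1\end{pmatrix},\quad
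k=b_-^{-1}=\frac1{\sqrt w}\begin{pmatrix}w&0\\ \beta&1\end{pmatrix},\quad
g=\frac1w\begin{pmatrix}w^2+\alpha\beta&\alpha\\ \beta&1\end{pmatrix}.\label{gauss}\ee

\subsection{Minimal surfaces in $\Sol$ from the principal chiral model}

From \eqref{gauss} we compute
\be I:=kjk^{-1}=\frac1w\begin{pmatrix}dw&d\alpha\\ d\beta&-dw\end{pmatrix},\qquad \frac12{\rm tr}\,j^2=\frac{dy^2+dw^2-dt^2}{w^2}.\ee
So the domain of the factorization is the Poincar\'e patch. Removing the factor $k$ from the whole extended solution, we obtain a matrix $m(\e)=l(\e)k^{-1}$ with $m(0)=b_+$, $m(\infty)=b_-$ and
\be m^{-1}dm=\frac{I+\e*I}{1+\e^2}-\frac1{2w}\begin{pmatrix}dw&0\\ 2d\beta&-dw\end{pmatrix}.\label{lax}\ee
Since $\det m=1$, we have $d(m_{21}/m_{11})=(m^{-1}dm)_{21}/m_{11}^2$ and $d(m_{12}/m_{22})=(m^{-1}dm)_{12}/m_{22}^2$. Near $\e=0$ and $\e=\infty$, respectively, \eqref{lax} therefore gives
\be d\,\frac{m_{21}}{m_{11}}=\e\,\frac{*d\beta}{w^2}+O(\e^2),\qquad d\,\frac{m_{12}}{m_{22}}=\frac1\e\,\frac{*d\alpha}{w^2}+O(\e^{-2}).\ee
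The first order failure of $m$ to be triangular at the two points thus defines a new field:
\be x:=\frac12\lim_{\e\to\infty}\frac{\e\,m_{12}}{m_{22}}-\frac12\lim_{\e\to0}\frac{m_{21}}{\e\,m_{11}},\qquad dx=\frac{*dt}{w^2}.\label{sym}\ee

In a conformal coordinate $\xi$, the chiral equation reads
\be d\,\frac{*dy}{w^2}=0,\qquad d\,\frac{*dt}{w^2}=0,\qquad \Delta\log w=\frac{|dt|^2-|dy|^2}{w^2}.\ee
Eliminating $t$ by means of \eqref{sym}, we arrive at
\be d\,\frac{*dy}{w^2}=0,\qquad d(w^2*dx)=0,\qquad \Delta\log w=w^2|dx|^2-\frac{|dy|^2}{w^2}.\ee
These are the equations of a harmonic map $(x,y,w)$ into the metric \eqref{sol}. Moreover $w^2x_\xi^2=-t_\xi^2/w^2$, so this map is conformal if and only if $g$ is. The construction is reversed by $dt=-w^2*dx$. Every simply connected minimal surface of $\Sol$ thus comes from the factorization \eqref{fac}. If $g$ parametrizes a spacelike graph $t=v(y,w)$, oriented by its projection, then $*dv$ is the one-form dual to $J\nl v/\sqrt{1-|\nl v|^2}$, and \eqref{sym} becomes \eqref{dual}. In particular, the graphs of $u$ and $v$ induce the same conformal structure on $P$.

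In the coordinates \eqref{pen}, the matrix $g$ takes the form
\be g=\frac1s\,R(\tau)+\frac1s\begin{pmatrix}-\cos\chi&\sin\chi\cos\theta\\ \sin\chi\cos\theta&\cos\chi\end{pmatrix},\quad R(\tau)=\begin{pmatrix}\cos\tau&\sin\tau\\-\sin\tau&\cos\tau\end{pmatrix}.\ee
The translation $\tau\to\tau+c$ is therefore the chiral symmetry $g\to R(c/2)\,g\,R(c/2)$. It does not respect the factorization, and on minimal surfaces of $\Sol$ it acts nonlocally, through \eqref{sym}. We also see that $g_{22}=(\cos\tau+\cos\chi)/s$ vanishes on the horizons $\tau=\pm\delta$. By Lemma 3, the functions $\ph_\pm$ record exactly where the chiral field reaches the boundary of the domain of \eqref{fac}.

\subsection{Entire graphs from quadratic differentials}

Write the metric of the graph of $v$ as $e^{2\omega}|d\xi|^2$ and its second fundamental form as ${\rm Re}\,(Q\,d\xi^2)$. The Codazzi and Gauss equations state that $Q$ is holomorphic and that
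\be \Delta\omega=e^{2\omega}-|Q|^2e^{-2\omega}.\label{sg}\ee
Since the conformal structures agree, $Q\,d\xi^2$ is also a holomorphic quadratic differential on the minimal graph. We need two known results. First, let $\Sigma$ be the unit disc or the plane, with $Q\not\equiv0$ in the second case. Then \eqref{sg} has exactly one solution for which $e^{2\omega}|d\xi|^2$ is complete \cite{W,WA}. Second, the graph of a maximal function defined on all of $D$ is complete \cite{Tr}.

\medskip

\noi{\bf Corollary 3}: {\it Every pair $(\Sigma,Q)$ as above is the conformal type and the differential of an entire minimal graph in $\Sol$ with $\ph_\pm\equiv+\infty$. For two such graphs with the same pair, the dual maximal surfaces differ by an isometry of $D\times\br$. The dual surface of an entire minimal graph is complete if and only if $\ph_\pm\equiv+\infty$.}

\begin{proof}
On a spacelike surface in $D\times\br$, the projection to the hyperbolic plane $(D,s^{-2}h)$ does not decrease lengths. If the surface is complete and connected, the projection is a covering map, hence a diffeomorphism. Together with the second result quoted above, this shows that the dual surface is complete exactly when $U=D$, that is, when $\ph_\pm\equiv+\infty$.

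The complete solution of \eqref{sg} defines a maximal immersion of $\Sigma$ into $D\times\br$, unique up to isometry. Its image is the graph of a maximal function $T$ on $D$. After a translation in $\tau$ we have $T(o')=0$, and then $|T(o)|<\pi$ and $U=D$, because $|\nl T|<1$ along the meridians. Lemma 3 and \eqref{dual} give the required minimal graph. The second assertion follows from the uniqueness of the complete solution.
\end{proof}

\section{Conclusions and outlook}

We have classified the entire graphs of constant mean curvature over the totally geodesic planes of $\Sol$. Those with a complete dual surface are governed by quadratic differentials, as in the Heisenberg space. The others exist because the triangular factorization of $SL(2,\br)$ is not global, and they include surfaces as simple as the planes $x=ay+b$ with $a\neq0$.

Two neighbouring questions are not settled here. If equality is allowed in (ii), the limit in our existence proof contains null rays. We expect its regular components to give complete graphs of Scherk type, and possibly all the complete minimal surfaces transverse to $\pd_x$ that are not entire graphs. One may also ask for the minimal graphs $x_3=u(x_1,x_2)$, whose direction is not that of a Killing field. The factorization of Section 3 still applies to them, but their chiral fields need not be immersions, so that the comparison argument of Section 2 would have to be replaced.

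\end{document}
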